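\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\WF}{\overline{\mathfrak{n}}^m}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\val}{\mathrm{val}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{assumption}[thm]{Working Hypotheses}
\numberwithin{equation}{section}

\begin{document}
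\title[Wavefront sets in arbitrary residue characteristic]{On wavefront sets and their upper bound in arbitrary residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 11F70, 20C33}
\keywords{Wavefront Sets, Depth Zero Representations, Local Arthur Packets, Base Change, Bad Primes}

\begin{abstract}
In this paper, we study wavefront sets of representations of reductive $p$-adic groups with no restriction on $p$. We compute the geometric wavefront set of every depth zero representation of a split semisimple group from its parahoric restrictions. This unconditional result extends the theorem of Barbasch--Moy and Okada, and the formula of Ciubotaru--Mason-Brown--Okada for unipotent representations, from large $p$ to all $p$. We then prove the upper bound conjecture, and the upper bound in the Jiang conjecture, for every connected reductive group over every $p$-adic field, assuming the expected properties of local Arthur packets, including their character identities for cyclic base change.
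\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$ of cardinality $q$, and let $G$ be a connected reductive group over $F$. Near the identity, the character of a representation $\pi$ of $G(F)$ of finite length is a combination of Fourier transforms of nilpotent orbital integrals. The maximal geometric orbits that occur form the wavefront set $\WF(\pi)$. Two conjectures bound it in terms of the dual group $\wh G$. Below, $\wh\pi$ is the Aubert--Zelevinsky dual of $\pi$ and $d_{BV}$ is the Barbasch--Vogan duality. The nilpotent orbit $\OO_\phi$ (resp.\ $\OO_\psi$) is the one given by the $\SL_2$ of an $L$-parameter $\phi$ (resp.\ the second $\SL_2$ of a local Arthur parameter $\psi$).

\begin{conj}[Upper Bound Conjecture, \cite{HLLS,CK25}]\label{conj UB}
Assume the local Langlands correspondence for $G$. If $\pi$ is irreducible, then every $\OO\in\WF(\pi)$ satisfies $\OO\le d_{BV}(\OO_{\phi_{\wh\pi}})$.
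\end{conj}

\begin{conj}[Jiang Conjecture, \cite{Jia14,LS26}]\label{conj J}
Assume the theory of local Arthur packets $\Pi_\psi$ for $G$.
\begin{enumerate}
\item[(i)] If $\pi\in\Pi_\psi$, then every $\OO\in\WF(\pi)$ satisfies $\OO\le d_{BV}(\OO_\psi)$.
\item[(ii)] If $G$ is quasi-split, then equality holds for some member of $\Pi_\psi$.
\end{enumerate}
\end{conj}

Hazeltine, Liu, Lo and Shahidi \cite{HLLS} reduced Conjectures \ref{conj UB} and \ref{conj J}(i) to anti-discrete representations. They also proved the case of inner forms of $\GL_n$, following \cite{MW87}, and announced a proof for classical groups by Liu, Lo, Shahidi and Zhang. For large $p$, Conjecture \ref{conj UB} is known for unipotent representations with real infinitesimal character \cite{CMBO25} and for $G_2$ \cite{CK25}. Atobe and Ciubotaru \cite{AC26} treated split classical groups, for large $p$ and under a hypothesis on twisted transfer. Lo \cite{Lo26} obtained the case of generic $\pi$ from properties of the Langlands correspondence. The real analogue of Conjecture \ref{conj J}(i) is proved in \cite{AIMV26}.

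The basic tool for computing wavefront sets is the theorem of Barbasch and Moy \cite{BM97}, developed by Okada \cite{Oka21}. It rests on the homogeneity theorem \cite{DeB02} and on lifting nilpotent orbits from the residue field, and so it requires $p$ to be large. Our first main result removes this restriction.

Let $G$ be split. For a facet $\tau$ of the building, let $\ol G_\tau$ be the reductive quotient of the parahoric subgroup $G_\tau$, and put $\pi^\tau=\pi^{G_{\tau,0+}}$. To each irreducible character $\sigma$ of $\ol G_\tau(k)$, Lusztig attaches a nilpotent orbit $\OO_\sigma$ of the \emph{complex} group with the root datum of $\ol G_\tau$ (see \S\ref{sec finite}). That group is a subgroup of $G_\C$, so $\OO_\sigma$ determines a geometric orbit $G\cdot\OO_\sigma$.

\begin{thm}\label{thm depth zero}
Let $G$ be split and semisimple over an arbitrary $p$-adic field $F$, and let $\pi$ be a depth zero representation of $G(F)$ of finite length. Then $\WF(\pi)$ is the set of maximal elements of
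\[
\Sigma(\pi):=\{G\cdot\OO_\sigma\mid \tau\text{ a facet},\ \sigma\text{ an irreducible constituent of }\pi^\tau\}.
\]
\end{thm}

\begin{cor}\label{cor unip}
Let $G$ be split and adjoint over an arbitrary $p$-adic field, and let $\pi$ be an irreducible unipotent representation with real infinitesimal character. Then $\WF(\pi)=\{d_{BV}(\OO_{\phi_{\wh\pi}})\}$, where $\phi_{\wh\pi}$ is Lusztig's parameter.
\end{cor}

These two results are unconditional. Our second main result concerns all groups, including exceptional, non-quasi-split and wildly ramified ones. For such groups the objects in Conjectures \ref{conj UB} and \ref{conj J} are themselves conjectural, and we list the properties we use in Working Hypotheses \ref{hyp}. Apart from a normalization on unipotent representations, they are standard desiderata. They include the twisted character identities for cyclic base change, which are not among the assumptions of \cite{HLLS}.

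\begin{thm}\label{thm general}
Let $G$ be any connected reductive group over any $p$-adic field.
\begin{enumerate}
\item Under (A1)--(A4) of Working Hypotheses \ref{hyp}, Conjecture \ref{conj J}(i) holds for $G$.
\item Under (A1)--(A5), Conjecture \ref{conj UB} holds for $G$.
\end{enumerate}
\end{thm}

We do not prove Conjecture \ref{conj J}(ii) in general; see \S\ref{sec limit}.

To prove Theorem \ref{thm depth zero}, we show that the geometric wavefront set is detected by certain linear combinations of the dimensions of the spaces of Moy--Prasad fixed vectors. These combinations come from geometric invariant theory over $k$. We then show that the dimensions are Laurent polynomials in $q$ that do not depend on $p$, so that identities between them can be checked for large $p$. The use of the Hesselink stratification to obtain counts that are independent of $p$ is borrowed from Clarke and Premet \cite{CP13}.

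To prove Theorem \ref{thm general}, we show that the wavefront set of a packet can only grow under suitable cyclic base changes. As local Galois groups are solvable, this reduces the bound to Corollary \ref{cor unip}. The comparison of twisted character expansions goes back to Konno \cite{Kon02} and Varma \cite{Var17}, and the positive sum over a packet is used as in \cite{AC26}. Unlike those papers, we need no transfer of nilpotent orbital integrals between different Lie algebras.

The paper is organized as follows. In \S\ref{sec wf} and \S\ref{sec packets}, we fix notation for wavefront sets and state the working hypotheses. In \S\ref{sec GIT}, we construct the test sets that detect a geometric orbit. In \S\ref{sec depth zero}, we prove Theorem \ref{thm depth zero} and Corollary \ref{cor unip}, using a key lemma on finite groups (Lemma \ref{lem key}). In \S\ref{sec BC}, we prove Theorem \ref{thm general}. In \S\ref{sec limit}, we discuss the limits of the method, and in \S\ref{sec key}, we prove the key lemma.

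\section{Wavefront sets}\label{sec wf}

Fix an additive character $\xi$ of $F$ that is trivial on the maximal ideal and non-trivial on the ring of integers. We view nilpotent orbits in the dual $\g^*$ of the Lie algebra. For a lattice $L\subset\g(F)$, put $L^\perp=\{Y\mid\xi(\langle Y,L\rangle)=1\}$, and put $\wh\varphi(Y)=\int\varphi(X)\xi(\langle Y,X\rangle)\,dX$.

For a virtual character $\Theta$, the local character expansion gives a combination $D_\Theta$ of nilpotent orbital integrals such that
\[
\int\varphi(X)\Theta(\exp X)\,dX=D_\Theta(\wh\varphi)
\]
for all $\varphi$ supported near $0$. Let $\NN(\Theta)\subset\g^*(F)$ be the support of $D_\Theta$. It is the closure of the union of the orbits with non-zero coefficient, and it is stable under $\varpi^{\pm2}$. We write $D_\pi$ and $\NN(\pi)$ if $\Theta=\Theta_\pi$. Then $\WF(\pi)$ is the set of maximal geometric orbits meeting $\NN(\pi)$. For a compact open set $U$, the homogeneity of orbital integrals gives
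\begin{equation}\label{eq hom}
D_\Theta(\one_{\varpi^{-2j}U})=\sum_d a_d\,q^{jd}\qquad(j\in\Z),
\end{equation}
where $a_d$ is the contribution of the orbits of dimension $d$ to $D_\Theta(\one_U)$.

Fix a lattice $L$. There is a constant $c$ such that, for large $m$, the set $K_m=\exp(\varpi^mL)$ is a group and
\[
\log(\exp A\exp B)\equiv A+B \pmod{\varpi^{2m-c}L}\qquad(A,B\in\varpi^mL).
\]
Fix $Y_0\in\g^*(F)$ and $i\in\Z$, and put $Y=\varpi^{-2j}Y_0$ and $m=2j-i$. For large $j$, the formula $\xi_Y(\exp X)=\xi(\langle Y,X\rangle)$ therefore defines a character of $K_m$, and
\begin{equation}\label{eq mult}
D_\pi\big(\one_{\varpi^{-2j}(Y_0+\varpi^iL^\perp)}\big)=\dim\mathrm{Hom}_{K_m}(\xi_Y,\pi).
\end{equation}

\begin{lemma}\label{lem pos}
\begin{enumerate}
\item[(a)] If a compact open set $U$ meets $\NN(\pi)$, then $D_\pi(\one_{\varpi^{-2j}U})>0$ for large $j$.
\item[(b)] If $\Theta=\sum m_\pi\Theta_\pi$ with all $m_\pi>0$, then $\NN(\Theta)=\bigcup\NN(\pi)$.
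\end{enumerate}
\end{lemma}

\begin{proof}
For large $i$, the set $U$ is a disjoint union of cosets of $\varpi^iL^\perp$, and $D_\pi$ is non-zero on the characteristic function of one of them. For large $j$, every coset contributes non-negatively by \eqref{eq mult}, and that one contributes positively by \eqref{eq hom}. This proves (a). If $U$ does not meet $\NN(\Theta)$, then $D_\Theta(\one_{\varpi^{-2j}U})=0$ for all $j$. By (a), the set $U$ then meets no $\NN(\pi)$. This proves (b).
\end{proof}

We shall also use the following. Let $M$ be a Levi subgroup of $G$, and let $\OO^\vee$ be a nilpotent orbit of $\wh M$. Then
\begin{equation}\label{eq ind}
\NN(\pi_M)\subset\ol{d_{BV}(\OO^\vee)}\ \Longrightarrow\ \NN(\pi)\subset\ol{d_{BV}(\wh G\cdot\OO^\vee)}
\end{equation}
for every subquotient $\pi$ of a representation parabolically induced from $\pi_M$. Indeed, wavefront sets are compatible with induction \cite[II.1.3]{MW87}, so is $d_{BV}$ \cite[Proposition A2(c)]{BV85}, and Lemma \ref{lem pos}(b) passes to subquotients. This is the mechanism behind the reductions in \cite{HLLS}.

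\section{Local Arthur parameters and local Arthur packets}\label{sec packets}

A local Arthur parameter is an $L$-homomorphism $\psi:W_F\times\SL_2(\C)\times\SL_2(\C)\to{}^LG$ that is bounded on $W_F$. Put $s_\psi=\psi(1,1,-1)$. For a finite extension $E/F$, let $\psi_E$ be the restriction of $\psi$ to $W_E\times\SL_2(\C)\times\SL_2(\C)$. We use the notions of endoscopy of \cite{KS99}. If the group $\mathcal G'$ in an endoscopic datum is not an $L$-group, we fix a $z$-pair and suppress it from the notation.

\begin{assumption}\label{hyp}
For every connected reductive group $G$ over every finite extension of the base field, and every $\psi$, there is a finite, possibly empty, set $\Pi_\psi$ of irreducible representations. If $G$ is quasi-split, there is also a stable virtual character $S\Theta_\psi$. They have the following properties.
\begin{enumerate}
\item[(A1)] Let $(G',\mathcal G',s_\psi)$ be the endoscopic datum in which $\wh G'$ is the connected centralizer of $s_\psi$ and $\mathcal G'=\wh G'\psi(W_F)$. Let $\psi'$ be the resulting parameter of $G'$. The transfer of $S\Theta_{\psi'}$ is a non-zero multiple of a sum
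\[
\Theta^+_\psi=\sum_{\pi\in\Pi_\psi}m_\pi\Theta_\pi\qquad\text{with all }m_\pi>0.
\]
\item[(A2)] Let $E/F$ be cyclic, let $R=\mathrm{Res}_{E/F}G_E$, and let $\theta$ be the automorphism of $R$ given by a generator of $\mathrm{Gal}(E/F)$. Suppose that a parameter $\wt\psi$ of $R$ comes from a parameter $\psi'$ of a twisted endoscopic datum of $(R,\theta)$. Then the transfer of $S\Theta_{\psi'}$ is a linear combination of twisted characters of $\theta$-stable members of $\Pi_{\wt\psi}$. Here $\Pi_{\wt\psi}$ is the packet of $G(E)$ attached to $\wt\psi$ by Shapiro's lemma.
\item[(A3)] Twisting $\psi$ by a bounded cocycle $W_F\to Z(\wh G)$ twists $\Pi_\psi$, and $S\Theta_\psi$ up to a scalar, by the associated character. If $G$ is split and $\psi$ comes from a parameter $\psi_M$ of a Levi subgroup, then every member of $\Pi_\psi$ is a subquotient of a representation induced from a member of $\Pi_{\psi_M}$.
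\item[(A4)] Suppose that $G$ is split and $\psi$ is trivial on $W_F$. Then every member of $\Pi_\psi$ is a constituent of the pull-back of an irreducible unipotent representation $\pi_0$ of $G_{ad}(F)$, with real infinitesimal character, such that Lusztig's parameter of $\wh\pi_0$ satisfies $\OO_{\phi_{\wh\pi_0}}\ge\OO_\psi$.
\item[(A5)] The local Langlands correspondence is compatible with the Langlands classification. If $\pi$ is tempered, then $\wh\pi\in\Pi_\psi$, where $\psi(w,x,y)=\phi_\pi(w,y)$.
\end{enumerate}
\end{assumption}

Property (A1) is the case $s=s_\psi$ of the character identities in \cite[Conjecture 6.1]{Art89}. Property (A2) is their analogue for base change, with no claim about the coefficients. For tempered parameters, see \cite{AC89} for $\GL_n$ and \cite{Kal22} for the general conjecture. Property (A5) is also assumed in \cite{HLLS}.

For anti-tempered $\psi$, (A4) only says that the Langlands correspondence extends Lusztig's classification \cite{Lus95} and is compatible with $G\to G_{ad}$. For other $\psi$, the inequality in (A4) comes from the closure ordering hypothesis of \cite{HLLS}, which we need only for parameters trivial on $W_F$. Theorem \ref{thm general}(2) uses the hypotheses only for anti-tempered parameters.

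\section{Semistable cosets in Moy--Prasad lattices}\label{sec GIT}

In \S\ref{sec GIT} and \S\ref{sec depth zero}, $G$ is a semisimple Chevalley group over $\Z$ with split maximal torus $T$, roots $\Phi$ and Weyl group $W$. We let the $p$-adic field $F$ vary. A quantity is called \emph{universal} if it is the value at $q$ of a Laurent polynomial that does not depend on $F$.

We identify the apartment $\mathcal A=X_*(T)\otimes\R$ with its dual by $(x,y)=\sum_{\alpha\in\Phi}\alpha(x)\alpha(y)$. For $x\in\mathcal A$ and $r\in\R$, the Moy--Prasad lattice $\g^*_{x,r}$ consists of the $Y$ whose weight components satisfy $\val(Y_\mu)+\mu(x)\ge r$. It equals $(\g_{x,(-r)+})^\perp$. The group $\ol G_x$ acts on $V_{x,r}=\g^*_{x,r}/\g^*_{x,r+}$. This pair is the reduction of a pair over $\Z$. Its complex form is the connected centralizer of $z=\exp(2\pi\sqrt{-1}\,x)$, acting on the eigenspace of $z$ in $\g^*$ with eigenvalue $\exp(2\pi\sqrt{-1}\,r)$.

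\subsection{The Hesselink stratification}
Let $H$ be a split reductive group with maximal torus $T$, let $V$ be a representation, and let $\eta$ be a rational point of $\mathcal A$ fixed by the Weyl group of $H$. A vector $v$ is \emph{$\eta$-semistable} if $\eta$ lies in the convex hull of the weights of $hv$ for every geometric point $h$ of $H$. Let $V^{ss}$ be the set of such vectors.

For rational $\beta\ne0$, let $V_{\ge\beta}$ (resp.\ $V_\beta$) be the sum of the weight spaces with $(\mu-\eta,\beta)\ge(\beta,\beta)$ (resp.\ with equality). Let $P_\beta\supset H_\beta$ be the parabolic and Levi subgroups defined by $\beta$. Let $Y_\beta$ be the set of $v\in V_{\ge\beta}$ whose component in $V_\beta$ is $(\eta+\beta)$-semistable for $H_\beta$. In every characteristic,
\begin{equation}\label{eq HN}
V(k)=\{0\}\sqcup V^{ss}(k)\sqcup\bigsqcup_\beta\ \bigsqcup_{h\in H(k)/P_\beta(k)}hY_\beta(k).
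\end{equation}
Here $\beta$ runs over the non-zero dominant points that are nearest to the origin in the convex hull of some set of shifted weights $\mu-\eta$. This is the stratification of \cite{Kem78,Hes79} with the Kirwan--Ness description of the strata (see \cite{CP13}), applied to the twist of $V$ by $-\eta$.

For a rational triple $(x,r,\eta)$, let $\Omega(x,r,\eta)\subset\g^*_{x,r}$ be the preimage of $V_{x,r}^{ss}(k)$, taking $H=\ol G_x$.

\begin{lemma}\label{lem HN}
There are finitely many points $(x_i,r_i)$, as close to $(x,r)$ as we wish, and polynomials $a_i$, all independent of $F$, such that
\[
D(\one_{\Omega(x,r,\eta)})=\sum_i a_i(q)\,D(\one_{\g^*_{x_i,r_i}})
\]
for every $G_x$-invariant linear form $D$ on the functions on $\g^*_{x,r}/\g^*_{x,r+}$.
\end{lemma}

\begin{proof}
We use induction on the dimension of $V=V_{x,r}$. If $\eta$ is not in the convex hull of the weights of $V$, then $\Omega$ is empty. Otherwise $V_\beta\ne V$ for all $\beta\ne0$. For small rational $\epsilon>0$, put $x'=x+\epsilon\beta$ and $r'=r+\epsilon(\eta+\beta,\beta)$. Then $\g^*_{x',r'}$ is the preimage of $V_{\ge\beta}$, and $(\ol G_{x'},V_{x',r'})=(H_\beta,V_\beta)$. So the preimage of $Y_\beta(k)$ is $\Omega(x',r',\eta+\beta)$. The preimage of $0$ is $\g^*_{x,r+\epsilon}$, and the index $[H(k):P_\beta(k)]$ is universal. The lemma now follows by applying $D$ to \eqref{eq HN}.
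\end{proof}

\subsection{Triples of a given type}
Let $\OO\ne0$ be a geometric nilpotent orbit. Let $\lambda\in X_*(T)$ be a Dynkin cocharacter of $\OO$, that is, one coming from an $\mathfrak{sl}_2$-triple through $\OO$. Let $M$ be its centralizer, let $\g^*(i)$ be its weight spaces, and put $\eta=2\lambda/(\lambda,\lambda)$. We say that a rational triple $(x,r,\eta)$ has \emph{type $\OO$} if all roots of $\ol G_x$ vanish on $\lambda$ and all weights of $V_{x,r}$ take the value $2$ on $\lambda$.

In characteristic zero, identify $\g^*$ with $\g$ by the Killing form, and put
\[
f(Y)=\prod_{i>0}\det\big(\mathrm{ad}(Y)^i:\g(-i)\to\g(i)\big)^i\qquad(Y\in\g^*(2)).
\]
This polynomial is defined over $\Q$ and has degree $m=(\lambda,\lambda)/2$. It transforms under $M$ by the character $\sum_\alpha\alpha(\lambda)\alpha=m\eta$. By $\mathfrak{sl}_2$-theory, $\{f\ne0\}$ is the open $M$-orbit in $\g^*(2)$, and it lies in $\OO$.

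\begin{lemma}\label{lem char0}
If $(x,r,\eta)$ has type $\OO$, then $V^{ss}_{x,r}=V_{x,r}\cap\{f\ne0\}$ over $\C$.
\end{lemma}

\begin{proof}
A vector on which $f$ is non-zero is $\eta$-semistable. Conversely, let $Y\in V^{ss}_{x,r}$. Suppose that $Y$ is not $\eta$-semistable for $M$. Kempf's optimal parabolic subgroup of $M$ depends only on the line $\C Y$, so it contains $z$. A maximal torus of it that contains $z$ also contains a destabilizing cocharacter \cite{Kem78}. This torus lies in the connected centralizer of $z$, which contradicts $Y\in V^{ss}_{x,r}$.

Thus some $M$-semi-invariant $f'$, of degree $m'>0$ and weight $m'\eta$, is non-zero at $Y$. The function $f'^m/f^{m'}$ is constant, because there is a dense orbit. Hence $f(Y)\ne0$.
\end{proof}

\begin{prop}\label{prop type}
Let $F$ be any $p$-adic field.
\begin{enumerate}
\item[(a)] Every $e\in\OO\cap\g^*(F)$ has a $G(F)$-conjugate in $\Omega(x,r,\eta)$ for some triple of type $\OO$.
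\item[(b)] If $(x,r,\eta)$ has type $\OO$, then every geometric nilpotent orbit $\OO'$ meeting $\Omega(x,r,\eta)$ satisfies $\OO'\ge\OO$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By the Jacobson--Morozov theorem over $F$, we may assume that $e\in\g^*(2)$ and $f(e)\ne0$. For $l\in M(F)$ and $x\in\mathcal A$, let $r(l,x)$ be the largest $r$ with $le\in\g^*_{x,r}$, and put
\[
h(l,x)=r(l,x)-(\eta,x)-\tfrac1m\val\big(f(le)/f(e)\big).
\]
Every monomial of $f$ has degree $m$ and weight $m\eta$. Hence $\val f(le)\ge m\,(r(l,x)-(\eta,x))-C$ for a constant $C$, and $h$ is bounded above.

For fixed $l$, the function $h(l,\cdot)$ is a minimum of affine functions. Their gradients lie in a fixed finite set of rational vectors, and their constant terms lie in $\frac1m\Z$. So its maximum is attained at a rational point, and the denominator of the maximum is bounded independently of $l$. Therefore $h$ attains a global maximum. After replacing $e$ by a conjugate, we may assume that it does so at $(1,x)$. Put $r=r(1,x)$.

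The image of $e$ in the weight $2$ part of $V_{x,r}$ is $\eta$-semistable for $\ol M_x$. Otherwise, \eqref{eq HN} gives $l\in M_x$ and $\beta$ such that $(\mu-\eta,\beta)>0$ for all weights $\mu$ of the image of $le$. Then $h(l,x+\epsilon\beta)>h(1,x)$ for small $\epsilon>0$, a contradiction.

Finally, replace $(x,r)$ by $(x+t\lambda,r+2t)$ for a generic rational $t$. This changes neither $\ol M_x$ nor the weight $2$ part of $V_{x,r}$, and it removes all other roots and weights. The new triple has type $\OO$.

(b) Put $H=\ol G_x$ and $V=V_{x,r}$, and let $Y\in\Omega\cap\OO'$. By the Jacobson--Morozov theorem and the Iwasawa decomposition, a $G_x$-conjugate of $Y$ has only weights $\ge2$ for some Dynkin cocharacter $\lambda'\in X_*(T)$ of $\OO'$. Let $V'\subset V$ be the sum of the weight spaces with $\mu(\lambda')\ge2$. Then $V^{ss}(k)$ meets $V'(k)$.

Apply Lemma \ref{lem HN} to the form $D(\varphi)=\sum_{h\in H(k)}\sum_{v\in V'(k)}\varphi(hv)$. The subspace $V'$ and the image $V_i$ of $\g^*_{x_i,r_i}$ are stable under Borel subgroups $B'$ and $B_i$ of $H$ containing $T$. By the Bruhat decomposition,
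\[
D(\one_{V_i})=\sum_{w\in W_H}|B_i(k)wB'(k)|\;q^{\dim(V_i\cap wV')}
\]
is universal. So $D(\one_\Omega)$ is universal. It is non-zero for $F$, hence also for $\Q_{p'}$ for almost all primes $p'$.

Thus $V^{ss}$ meets $V'$ in almost all characteristics. This is a first order condition, so it also holds over $\C$. By Lemma \ref{lem char0}, the orbit $\OO$ meets the sum of the $\lambda'$-weight spaces of weight $\ge2$, which lies in $\ol{\OO'}$.
\end{proof}

\section{Proofs of the main results for depth zero representations}\label{sec depth zero}

\subsection{Finite reductive groups}\label{sec finite}
Let $H$ be a split connected reductive group over $k$, with maximal torus $T$ and Weyl group $W_H$. Let $R_{w,\vartheta}$ be the Deligne--Lusztig character attached to a character $\vartheta$ of $T_w(k)$. A class function is \emph{uniform} if it is a combination of these. For a virtual character $\sigma$, put
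\[
\chi_\sigma(w)=\sum_\vartheta\langle\sigma,R_{w,\vartheta}\rangle\qquad(w\in W_H).
\]
On unipotent elements, the uniform projection of $\sigma$ equals $|W_H|^{-1}\sum_w\chi_\sigma(w)Q_w$, where $Q_w$ is the Green function. The following key lemma is proved in \S\ref{sec key}.

\begin{lemma}\label{lem key}
Let $\nu\in X_*(T)\otimes\R$ and $r\ge0$, and let $U\subset H$ be the product of the root groups with $\alpha(\nu)>r$. There are Laurent polynomials $b_w$, depending only on the root datum, $\nu$ and $r$, such that in every characteristic and for every $\sigma$,
\[
\dim\sigma^{U(k)}=|W_H|^{-1}\sum_w\chi_\sigma(w)\,b_w(q).
\]
\end{lemma}

Now let $\sigma$ be irreducible. If $H$ has connected center, then $\sigma$ belongs to a semisimple element $s$ of the dual group and to a family $\mathcal F$ of representations of the Weyl group $W(s)$ of its centralizer. Take the special representation in $\mathcal F\otimes\mathrm{sgn}$ and apply $j$-induction to $W_H$. The result is the Springer representation of a nilpotent orbit $\OO_\sigma$ of the complex group \cite[\S13.3]{Lus84}. Here the trivial representation corresponds to the regular orbit. In general, we use a regular embedding of $H$ and a character lying over $\sigma$.

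In large characteristic, let $\Gamma_X$ be the generalized Gelfand--Graev character of a nilpotent element $X$.

\begin{lemma}\label{lem counterpart}
There are an integer $N$ prime to $q$, a constant $c>0$, and for every large prime $p'\equiv q\pmod N$ a character $\sigma'$ of $H(\FF_{p'})$, such that $\chi_\sigma=c\chi_{\sigma'}$ and the following hold.
\begin{enumerate}
\item[(a)] If $X\notin\ol{\OO_\sigma}$, then $\Gamma_X$ is orthogonal to the uniform projection of $\sigma'$.
\item[(b)] For $X\in\OO_\sigma$, the multiplicities $\langle\sigma',\Gamma_X\rangle$ are bounded independently of $p'$ and are not all zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Restriction along a regular embedding preserves $\chi$, and conjugate constituents have the same $\chi$. So we may assume that $H$ has connected center. Let $N$ be the order of $s$. Identifying $N$-th roots of unity, we get an element $s'$ in characteristic $p'$ with the same group $W(s)$ and the same action of Frobenius.

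By \cite[Theorem 4.23]{Lus84}, there is an irreducible $\sigma'$ in the series of $s'$ and the family $\mathcal F$ with $\chi_{\sigma'}=\chi_\sigma$. Moreover, its uniform projection is a combination of characters of that family. All these characters have wave front set $\OO_\sigma$, by \cite[Theorem 11.2]{Lus92}, and they are orthogonal to $\Gamma_X$ for $X\notin\ol{\OO_\sigma}$, by \cite{AA07}. This gives (a). Part (b) is contained in \cite[Theorem 11.2]{Lus92}.
\end{proof}

\subsection{Dimensions of fixed vectors}
Let $\pi$ be a virtual depth zero representation of $G(F)$. For an element $w$ of finite order in the affine Weyl group, choose a facet $\tau\subset\mathcal A$ fixed by $w$, and put $\chi_\pi(w)=\chi_{\pi^\tau}(w)$. Passing to a larger facet replaces $\pi^\tau$ by its Harish-Chandra restriction. The fixed set of $w$ is connected, so the transitivity of Deligne--Lusztig induction shows that $\chi_\pi(w)$ does not depend on $\tau$. Thus $\chi_\pi$ lies in the space $\mathcal X$ of functions on the elements of finite order that are invariant under the extended affine Weyl group. This space has finite dimension and does not depend on $F$.

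\begin{prop}\label{prop dim}
For $y\in\mathcal A$ and $r\ge0$, there is a linear map $\Lambda_{y,r}$ from $\mathcal X$ to Laurent polynomials such that, for all $F$ and $\pi$,
\[
\dim\pi^{G_{y,r+}}=\Lambda_{y,r}(\chi_\pi)(q).
\]
\end{prop}

\begin{proof}
We may assume that $\pi$ is a representation and that $y$ lies in the closure of an alcove that has $0$ as a vertex. Let $I$ be the Iwahori subgroup of this alcove. Then $K=G_{y,r+}$ is normal in $I$. Let $e_K$ be the projector onto $K$-fixed vectors.

The space $\pi^K$ is spanned by the spaces $e_K\pi^{G_{x,0+}}$, with $x$ in the building. We first show that a bounded set of points $x$, independent of $F$, suffices. Conjugating by $I$, we may assume that $x\in\mathcal A$. Choose simple roots for which $x-y$ is dominant. Suppose that $\alpha(x-y)>r$ for a simple root $\alpha$, with fundamental coweight $\omega$, and put $x'=x-\epsilon\omega$ for small $\epsilon>0$. An affine root that vanishes at $x$ and is positive at $x'$ takes a value $>r$ at $y$. Hence $G_{x',0+}\subset(K\cap G_x)G_{x,0+}$, and so
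\[
e_K\pi^{G_{x,0+}}\subset e_K\pi^{G_{x',0+}}.
\]
The same inclusion holds if $x'$ lies in the closure of the facet of $x$. Moving $x$ in this way across finitely many facets, we reach a point with $0\le\alpha(x-y)\le r$ for all simple $\alpha$.

For an integer $n>0$, put $\mathcal A_n=\{x\in\mathcal A\mid|\alpha(x)|\le n\text{ for all }\alpha\in\Phi\}$. Then $I\cdot\mathcal A_n$ is a finite subcomplex of the building. It is convex, being the fixed set of $G_{0,n}$. By the previous paragraph, there is an $n$, independent of $F$ and $\pi$, such that $\pi^K$ lies in $\pi_n=\sum_{x\in I\cdot\mathcal A_n}\pi^{G_{x,0+}}$.

By \cite[Theorem 2.4]{MS10}, the chain complex of this convex subcomplex with coefficients $\pi^\tau$ is a resolution of $\pi_n$. Taking $K$-invariants, and using that $K$ is normal in $I$, we get
\[
\dim\pi^K=\sum_{\tau\subset\mathcal A_n}(-1)^{\dim\tau}\,[I:K(I\cap G_\tau)]\,\dim(\pi^\tau)^{K\cap G_\tau}.
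\]
Each index is a power of $q$ whose exponent is a count of affine roots. The image of $K\cap G_\tau$ in $\ol G_\tau(k)$ is the product of the root groups with $\alpha(y-x)>r$, where $x\in\tau$. So Lemma \ref{lem key} applies to every term.
\end{proof}

\begin{lemma}\label{lem realize}
For large primes $p'$, every element of $\mathcal X$ is $\chi_{\pi'}$ for a complex combination $\pi'$ of irreducible depth zero representations of $G(\Q_{p'})$ such that all $\pi'^\tau$ are uniform.
\end{lemma}

\begin{proof}
Let $w$ have finite order, and let $\tau$ be a maximal facet fixed by $w$. Then $w$ is elliptic in the Weyl group of $\ol G_\tau$. For large $p'$, there is a character $\vartheta$ of $T_w(\FF_{p'})$ whose dual semisimple element has trivial stabilizer in $W$. Then $\mathrm{sgn}(w)R_{w,\vartheta}$ is irreducible and cuspidal. Let $\pi'_w$ be an irreducible representation of $G(\Q_{p'})$ that contains it.

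Any two depth zero minimal $K$-types of $\pi'_w$ are associate \cite{MP96}. By the choice of $\vartheta$, their Harish-Chandra inductions are irreducible. So every constituent of every parahoric restriction of $\pi'_w$ has the form $\mathrm{sgn}(w)R_{w_1,\vartheta_1}$, with $w_1$ conjugate to $w$ in the extended affine Weyl group. Hence $\chi_{\pi'_w}$ is a non-zero multiple of the characteristic function of the class of $w$.
\end{proof}

\subsection{Proof of Theorem \ref{thm depth zero}}
Choose one integer $N$ that works in Lemma \ref{lem counterpart} for the constituents of all $\pi^\tau$. Let $p'$ run over the large primes congruent to $q$ modulo $N$, and choose $\pi'$ as in Lemma \ref{lem realize} with $\chi_{\pi'}=\chi_\pi$. For $\Q_{p'}$, the exponential map matches the Moy--Prasad filtrations of positive depth, and the character expansion of $\pi'$ is valid on all topologically nilpotent elements \cite{DeB02}.

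\emph{Step 1: every geometric orbit meeting $\NN(\pi')$ is $\le$ some element of $\Sigma(\pi)$.} We use the test functions of \cite{BM97}; see also \cite{Oka21}. Each rational nilpotent orbit $\mathbf o$ over $\Q_{p'}$ is the lift of a nilpotent element $X$ for some $\ol G_\tau$, and its geometric orbit is the saturation of that of $X$. There is a function on which $\Theta_{\pi'}$ takes the value $\langle\pi'^\tau,\Gamma_X\rangle$, up to a non-zero factor. The Fourier transform of the orbital integral of an orbit $\mathbf o'$ is non-zero on this function if $\mathbf o'=\mathbf o$, and it vanishes on it unless $\mathbf o$ lies in the closure of $\mathbf o'$.

If $\mathbf o$ is maximal in $\NN(\pi')$, it follows that $\langle\pi'^\tau,\Gamma_X\rangle\ne0$. On unipotent elements, $\pi'^\tau$ is a combination of the uniform projections of the characters $\sigma'$, where $\sigma$ runs over the constituents of $\pi^\tau$. So $X\in\ol{\OO_\sigma}$ for one of them, by Lemma \ref{lem counterpart}(a).

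\emph{Step 2: comparison of the two fields.} Fix a triple $(x,r,\eta)$, and write $\Omega$ and $\Omega'$ for the sets it defines over $F$ and over $\Q_{p'}$. In the notation of Lemma \ref{lem HN}, and for $2j>r$, define a Laurent polynomial
\[
\mathcal R_j=\sum_ia_i\,\Lambda_{x_i,\,2j-r_i}(\chi_\pi).
\]
In the range of the character expansion, $\dim\pi^{G_{y,t+}}=D_\pi(\one_{\g^*_{y,-t}})$. So Lemma \ref{lem HN} and Proposition \ref{prop dim} give
\begin{align}
\mathcal R_j(q)&=D_\pi(\one_{\varpi^{-2j}\Omega})&&\text{for large }j,\label{eq RF}\\
\mathcal R_j(p')&=D_{\pi'}(\one_{p'^{-2j}\Omega'})&&\text{for all }j\text{ with }2j>r.\label{eq RF'}
\end{align}

\emph{Step 3: every geometric orbit $\OO\ne0$ meeting $\NN(\pi)$ is $\le$ some element of $\Sigma(\pi)$.} By Proposition \ref{prop type}(a), there is a triple of type $\OO$ such that $\Omega$ meets $\NN(\pi)$. By Lemma \ref{lem pos}(a) and \eqref{eq RF}, we have $\mathcal R_j(q)>0$ for some $j$. Then $\mathcal R_j(p')\ne0$ for almost all $p'$, so $\Omega'$ meets $\NN(\pi')$ by \eqref{eq RF'}. Now apply Proposition \ref{prop type}(b) and Step 1.

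\emph{Step 4: every maximal element $\OO=G\cdot\OO_\sigma$ of $\Sigma(\pi)$ meets $\NN(\pi)$.} This is clear if $\OO=0$. Otherwise, let $\sigma$ be a constituent of $\pi^\tau$, and let $\lambda$ be a Dynkin cocharacter of $\OO_\sigma$. It is also one for $\OO$. Take a rational point $x_0\in\tau$ and a small rational $t>0$, and put $x=x_0-t\lambda$ and $r=-2t$. Then $(x,r,\eta)$ has type $\OO$.

Let $U_i\subset\ol G_\tau$ be the product of the root groups with $\alpha(\lambda)\le-i$. The group $H=\ol G_x$ is the centralizer of $\lambda$ in $\ol G_\tau$, and $V=V_{x,r}$ is the dual of $U_2/U_3$. For a virtual character $\rho$ of $\ol G_\tau(k)$, let $\gamma(\rho)$ be the sum of the multiplicities in $\rho$ of the characters of $U_2(k)$ given by the elements of $V^{ss}(k)$. By Lemma \ref{lem HN}, this is a universal combination of dimensions of fixed vectors under subgroups of the kind in Lemma \ref{lem key}. Hence
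\[
\gamma(\rho)=\Gamma(\chi_\rho)(q),
\]
where $\Gamma$ is a linear map to Laurent polynomials that does not depend on $F$.

We claim that $\gamma(\sigma)>0$. By Lemma \ref{lem char0}, in characteristic zero, and so for large $p'$, the set $V^{ss}$ is the open $H$-orbit in $V$. It meets every rational form of $\OO_\sigma$. The character of $U_2$ given by $X\in V^{ss}$ induces to $p'^{\,a}\Gamma_X$, for a fixed $a$. Therefore
\[
\Gamma(\chi_\sigma)(p')=c\,p'^{\,a}\sum_X\frac{|H(\FF_{p'})|}{|Z_H(X)(\FF_{p'})|}\,\langle\sigma',\Gamma_X\rangle,
\]
where $X$ runs over the boundedly many $H(\FF_{p'})$-orbits in $V^{ss}(\FF_{p'})$. The groups $Z_H(X)$ are reductive and have boundedly many components. So each fraction is the value at $p'$ of one of finitely many rational functions, all positive on $(1,\infty)$. By Lemma \ref{lem counterpart}(b), for infinitely many $p'$ the right side is given by one and the same non-zero, non-negative combination of these functions. Hence $\Gamma(\chi_\sigma)$ is positive on $(1,\infty)$, and in particular at $q$. This proves the claim, and it follows that $\gamma(\pi^\tau)>0$.

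By Proposition \ref{prop type}(b), Step 1 and the maximality of $\OO$, the set $\Omega'$ meets $\NN(\pi')$ only inside $\OO$. Moreover, $D_{\pi'}(\one_{\Omega'})=\gamma(\pi'^\tau)$, because the expansion is valid on $G_{x,2t}$. Thus \eqref{eq hom} and \eqref{eq RF'} give
\[
\mathcal R_j(p')=p'^{\,j\dim\OO}\,\Gamma(\chi_{\pi^\tau})(p')\qquad(j\ge0).
\]
This is an identity of Laurent polynomials, as it holds for infinitely many $p'$. Evaluating at $q$ and using \eqref{eq RF}, we find that $\Omega$ meets $\NN(\pi)$. By Proposition \ref{prop type}(b), it does so in a geometric orbit $\ge\OO$, and by Step 3 this orbit is $\OO$.

Steps 3 and 4 prove the theorem.\qed

\subsection{Proof of Corollary \ref{cor unip}}
Lusztig's classification \cite{Lus95} holds for all $p$. It labels $\wh\pi$ by a triple $(q^\nu,n,\rho)$, where $\nu$ is a real cocharacter of $\wh G$ and $n\in\OO_{\phi_{\wh\pi}}$. The same data $(\nu,n,\rho)$ define a representation $\wh\pi_{F'}$ over every $p$-adic field $F'$.

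The unipotent characters in the parahoric restrictions of $\wh\pi_{F'}$ are obtained by restricting a Hecke algebra module to finite Hecke subalgebras. By deformation, their labels and multiplicities do not depend on $F'$. Those of the dual representation $\pi_{F'}$ are obtained by Alvis--Curtis duality. These statements concern only Hecke algebras; see \cite[\S\S3--4]{CMBO25}. Hence $\Sigma(\pi_{F'})$ does not depend on $F'$, and by Theorem \ref{thm depth zero} neither does $\WF(\pi_{F'})$. In large residue characteristic, this set is $\{d_{BV}(\OO_{\phi_{\wh\pi}})\}$ by \cite[Theorem 1.4.1]{CMBO25}.\qed

\section{Proofs of the main results for general groups}\label{sec BC}

Now $G$ is any connected reductive group over $F$. Let $E/F$ be cyclic of prime degree $n$, and let $R$ and $\theta$ be as in (A2). We use the additive character $\xi\circ\mathrm{tr}_{E/F}$ of $E$, and we view $\g^*(F)$ inside $\g^*(E)$. Twisted characters are locally integrable functions \cite{Clo87}.

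\subsection{Twisted characters}
The first lemma is unconditional, and it allows $n=p$.

\begin{lemma}\label{lem twisted}
Let $\wt\Theta$ be a linear combination of the twisted characters of a finite set $\mathcal S$ of $\theta$-stable irreducible representations of $G(E)$. Let $\Theta$ be a virtual character of $G(F)$ such that $\Theta(\exp nX)=\wt\Theta(\exp(X)\theta)$ for all regular $X\in\g(F)$ near $0$. Then $\NN(\Theta)\subset\bigcup_{\Pi\in\mathcal S}\NN(\Pi)$.
\end{lemma}

\begin{proof}
Write $\g(E)=\g(F)\oplus\mathfrak q$, where $\mathfrak q$ is the kernel of the trace. The map $1-\theta$ is invertible on $\mathfrak q$. Choose a $\theta$-stable lattice $L=L_0\oplus L_1$ adapted to this decomposition, and apply \S\ref{sec wf} to $R(F)=G(E)$.

Let $Y_0\in\g^*(F)$ lie outside all $\NN(\Pi)$, and let $i$ be so large that $Y_0+\varpi^iL^\perp$ does too. Put $Y=\varpi^{-2j}Y_0$ and $m=2j-i$, with $j$ large. By \eqref{eq mult}, the character $\xi_Y$ of $K_m$ occurs in no $\Pi\in\mathcal S$. Its projector is therefore zero on each $\Pi$, and
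\[
\int_{K_m}\ol{\xi_Y(g)}\,\wt\Theta(g\theta)\,dg=0.
\]
Consider the map
\[
(Z,X)\mapsto\log\big(\exp Z\cdot\exp X\cdot\theta(\exp Z)^{-1}\big),\qquad Z\in\varpi^m(1-\theta)^{-1}L_1,\quad X\in\varpi^mL_0 .
\]
For large $m$, it is a bijection onto $\varpi^mL$ with constant Jacobian. It is congruent to $(1-\theta)Z+X$ modulo $\varpi^{2m-c'}L$, for a constant $c'$. For large $j$, the character $\xi\circ\mathrm{tr}\langle Y,\cdot\rangle$ is trivial on this last lattice, and it is trivial on $\mathfrak q$. As $\wt\Theta$ is invariant under conjugation, we obtain
\[
\int_{\varpi^mL_0}\ol{\xi(\langle Y,nX\rangle)}\,\Theta(\exp nX)\,dX=0.
\]
This says that $D_\Theta(\one_{\varpi^{-2j}U})=0$ for large $j$, where $U=Y_0+\varpi^i(nL_0)^\perp$. By \eqref{eq hom}, $D_\Theta(\one_U)=0$. Every compact open set outside $\bigcup\NN(\Pi)$ is a finite disjoint union of such sets $U$, which proves the lemma.
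\end{proof}

\subsection{Reduction by base change}
Put $\NN(\Pi_\psi)=\bigcup_{\pi\in\Pi_\psi}\NN(\pi)$.

\begin{prop}\label{prop BC}
Assume (A1)--(A3). If $n=2$, assume that $E$ embeds in a cyclic quartic extension of $F$. Then $\NN(\Pi_\psi)\subset\NN(\Pi_{\psi_E})$.
\end{prop}

\begin{proof}
Let $s=s_\psi$, and let $(G',\mathcal G',s)$ and $\psi'$ be as in (A1). Note that $s^2=1$, that $s\in\wh G'$, and that $s$ is central in $\mathcal G'$.

\emph{Step 1: a twisted datum with the same group $\mathcal G'$.} Write $\wh R=\wh G^{\,n}$, where $\wh\theta$ permutes the factors cyclically. An element of $W_F$ acts on each factor and permutes the factors through its image in $\Z/n$. Let $\iota:{}^LG\to{}^LR$ be the diagonal embedding.

If $n$ is odd, put $\tilde s=(s,\dots,s)$ and $\tilde\iota=\iota|_{\mathcal G'}$. If $n=2$, choose a lift $\kappa:W_F\to\Z/4$ of the map $W_F\to\Z/2$. Put $\tilde s=(s,1)$ and
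\[
c_0=(1,1),\quad c_1=(s,1),\quad c_2=(s,s),\quad c_3=(1,s).
\]
For $g\in\mathcal G'$ lying over $w\in W_F$, put $\tilde\iota(g)=c_{\kappa(w)}\iota(g)$. The relation $c_{a+1}=c_1\wh\theta(c_a)$ shows that $\tilde\iota$ is a homomorphism. The relation $\tilde s\,\wh\theta(c_a)\,\wh\theta^a(\tilde s)^{-1}=c_a$ shows that its image commutes with $\tilde s\wh\theta$.

In both cases, the connected centralizer of $\tilde s\wh\theta$ is the diagonal copy of $\wh G'$, and the product of the coordinates of $\tilde s$ is $s$. So $(G',\mathcal G',\tilde s,\tilde\iota)$ is an endoscopic datum of $(R,\theta)$. By Shapiro's lemma, $\tilde\iota\circ\psi$ corresponds to the parameter $s^\varepsilon\psi_E$ of $G_E$. Here $\varepsilon:W_E\to\Z/2$ is trivial if $n$ is odd, and it is $\kappa/2$ if $n=2$.

\emph{Step 2: the two transfers agree near the identity.} Let $X\in\g(F)$ be regular and small, and put $\delta=\exp(X)\theta$ and $\gamma=\exp(nX)$. By the Weyl integration formula, the transfer of $S\Theta_{\psi'}$ to $G$ takes at $\gamma$ the value
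\[
C\,|D^G(\gamma)|^{-1/2}\sum_{\gamma'}\Delta(\gamma',\gamma)\,|D^{G'}(\gamma')|^{1/2}\,S\Theta_{\psi'}(\gamma').
\]
Here $C\ne0$ is a constant, $\gamma'$ runs over the stable classes that correspond to $\gamma$, and $\Delta$ omits the factor $\Delta_{IV}$. The twisted transfer at $\delta$ is given by the same formula, with the twisted factor $\wt\Delta(\gamma',\delta)$. Indeed, $\gamma$ is the norm of $\delta$, so the discriminants agree and the same classes $\gamma'$ occur. They are all close to $1$.

We claim that $\wt\Delta(\gamma',\delta)/\Delta(\gamma',\gamma)$ is constant for small $X$. This is a special case of the descent of transfer factors \cite{Wal08}, and it can be read off from \cite[\S4]{KS99} as follows. Take the inner twisting and the splitting of $R$ induced by those of $G$. The torus attached to $\delta$ is $\mathrm{Res}_{E/F}T_E$ for a maximal torus $T$ of the quasi-split form of $G$. Its invariants and coinvariants are both $T$, and its restricted roots are the roots of $T$. Use the same $a$-data and $\chi$-data on both sides.
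\begin{itemize}
\item The terms $\Delta_I$ pair the splitting invariant of $T$ with the image of $\tilde s$, respectively with $s$. That image is the product of the coordinates, so the terms agree.
\item The terms $\Delta_{II}$ agree, because for every root $\alpha$ the value $N\alpha(\delta)$ is $\alpha(\gamma)$.
\item In the relative term $\Delta_{III}$, the elements that conjugate $\delta$ into the torus can be chosen $\theta$-fixed. The hypercohomology invariant is then the product of two classes. The first is the image of the untwisted invariant, and it contributes the untwisted term $\Delta_{III_1}$. The second comes from rational points of a torus that are close to $1$, and it contributes the value of a smooth character there. This value is $1$ for small $X$, as is the untwisted term $\Delta_{III_2}$.
\end{itemize}
There are finitely many conjugacy classes of tori, so the claim follows.

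\emph{Step 3: conclusion.} By Step 2, (A1) and (A2), Lemma \ref{lem twisted} applies to $\Theta^+_\psi$ and the $\theta$-stable members of $\Pi_{s^\varepsilon\psi_E}$. With Lemma \ref{lem pos}(b), this gives
\[
\NN(\Pi_\psi)=\NN(\Theta^+_\psi)\subset\NN(\Pi_{s^\varepsilon\psi_E}).
\]
Finally, $\psi_E$ and $s^\varepsilon\psi_E$ define the same endoscopic datum in (A1). The resulting parameters of $G'_E$ differ by the central cocycle $s^\varepsilon$. By (A3), their stable characters are proportional near $1$, and hence so are $\Theta^+_{\psi_E}$ and $\Theta^+_{s^\varepsilon\psi_E}$. By Lemma \ref{lem pos}(b) again, $\NN(\Pi_{s^\varepsilon\psi_E})=\NN(\Pi_{\psi_E})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm general}}
(1) Use the Galois form of ${}^LG$. The image of inertia under $\psi$ is finite. Let $S$ be the identity component of the Zariski closure of the group generated by the image of a Frobenius element. It is a torus in $\wh G$ that commutes with the image of $\SL_2\times\SL_2$. For every sufficiently large finite Galois extension $E/F$, the group $G_E$ is split, $\psi_E$ is trivial on inertia, and $\psi(W_E)\subset S$.

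Let $F_1/F$ be the unramified quadratic extension, and put $F_2=F_1(\sqrt{-1})$. We may assume that $E\supset F_2$. As $\mathrm{Gal}(E/F)$ is solvable, $F\subset F_1\subset F_2\subset E$ refines to a tower of cyclic extensions of prime degree.

A quadratic extension generated by $\sqrt a$ embeds in a cyclic quartic extension exactly when the Hilbert symbol $(a,-1)$ is trivial. This holds for $F_1/F$, which is unramified. It holds for $F_2/F_1$, because $F_1$ splits every quaternion algebra over $F$. It holds for all later steps, because $-1$ is then a square. So Proposition \ref{prop BC} applies to every step, and it suffices to prove the bound for $\Pi_{\psi_E}$.

Let $\wh M$ be the centralizer of $S$ in $\wh G$. It is dual to a Levi subgroup $M$ of $G_E$. The parameter $\psi_E$ comes from the twist, by a cocycle in $Z(\wh M)$, of a parameter $\psi_0$ of $M$ that is trivial on $W_E$. By (A4), Corollary \ref{cor unip} and Lemma \ref{lem pos}(b), and since $d_{BV}$ reverses the order, $\NN(\Pi_{\psi_0})$ lies in the closure of $d_{BV}(\OO_{\psi_0})$. Twisting by a character does not change wavefront sets. By (A3) and \eqref{eq ind}, $\NN(\Pi_{\psi_E})$ lies in the closure of $d_{BV}(\wh G\cdot\OO_{\psi_0})=d_{BV}(\OO_\psi)$.

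(2) We argue as in \cite{HLLS,CK25}. The representation $\wh\pi$ is the Langlands quotient of a representation induced from a twist of a tempered representation $\pi_M$ of a Levi subgroup $M$. By (A5), $\OO_{\phi_{\wh\pi}}=\wh G\cdot\OO_{\phi_{\pi_M}}$. By (A5) and Part (1) for $M$, the set $\NN(\wh\pi_M)$ lies in the closure of $d_{BV}(\OO_{\phi_{\pi_M}})$. The Aubert--Zelevinsky involution commutes with induction, so $\pi$ is a subquotient of a representation induced from a twist of $\wh\pi_M$. Now apply \eqref{eq ind}.\qed

\section{Limitation of the method}\label{sec limit}

Theorem \ref{thm general} is conditional, and we do not verify Working Hypotheses \ref{hyp} for any new group. It also gives only the upper bound. The trace of $\theta$ on a non-zero isotypic space can vanish, so the inclusion in Lemma \ref{lem twisted} cannot be reversed without information on multiplicities. For split adjoint groups and parameters that are trivial on $W_F$ and on the first $\SL_2$, the bound is attained by Corollary \ref{cor unip}. For general parameters, our argument does not reach Conjecture \ref{conj J}(ii).

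Theorem \ref{thm depth zero} concerns geometric orbits only. The sets $\Omega(x,r,\eta)$ need not separate the rational forms of an orbit, and the number of these forms does depend on $F$.

\section{Proof of Lemma \ref{lem key}}\label{sec key}

Choose a Borel subgroup $B\supset T$ for which $\nu$ is dominant. Then $U$ is a normal subgroup scheme of $B$ over $\Z$. Put $\mathcal I=\Ind_{U(k)}^{H(k)}1$. For every $\vartheta$, we have
\[
\langle\mathcal I,R_{w,\vartheta}\rangle=|U(k)|^{-1}\sum_{u\in U(k)}Q_w(u)=:b_w.
\]
Since $\dim\sigma^{U(k)}=\langle\sigma,\mathcal I\rangle$, it suffices to show that $b_w$ is universal and that $\mathcal I$ is uniform.

\subsection{The numbers $b_w$ are universal}
Let $\mathcal K$ be the direct image of $\ol\Q_\ell$ under the Grothendieck--Springer map $\wt H\to H$, where $\ell\ne p$. In every characteristic, $Q_w(u)$ is the trace of $w$ times Frobenius on the stalk $\mathcal K_u$ (\cite{Lus90}, \cite[Theorem 5.5]{Sho95}). Let $Z\subset\wt H$ be the preimage of $U$. It consists of the pairs $(u,B')$ with $u\in U\cap B'$.

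As $U$ is normal in $B$, the part of $Z$ over the Bruhat cell of $y\in W_H$ is isomorphic over $\Z$ to $\mathbb A^{\ell(y)}\times(U\cap yBy^{-1})$, which is an affine space. So $H_c^*(Z_{\ol k})=H^*_c(U_{\ol k},\mathcal K)$ is concentrated in even degrees, and Frobenius has the single eigenvalue $q^i$ in degree $2i$. Hence
\[
\sum_{u\in U(k)}Q_w(u)=\sum_iq^i\,\mathrm{tr}\big(w,H_c^{2i}(Z_{\ol k})\big).
\]

It remains to compare these traces with those in characteristic zero. We work over the valuation ring of $\ol\Q_p$. The map $\wt H\to H$ is proper, and $\wt H$ is smooth over the base. So $\mathcal K=Rj_*j^*\mathcal K$, where $j$ is the inclusion of the generic fiber. The action of $W_H$ on $j^*\mathcal K$ therefore extends to $\mathcal K$. On the regular semisimple locus it is given by deck transformations. The restriction of $\mathcal K$ to the special fiber is the intermediate extension from that locus, so the action there is the usual one.

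By the paving, the compactly supported direct images of $\mathcal K|_U$ are constant sheaves on the base. Their special and generic stalks are thus isomorphic representations of $W_H$. So the traces above are those for $Z_\C$, and $b_w$ is universal.

\subsection{The character $\mathcal I$ is uniform}
By the Bruhat decomposition and the normality of $U$ in $B$,
\[
\langle\mathcal I,\mathcal I\rangle=|U(k)|^{-2}\sum_{y\in W_H}|B(k)yB(k)|\cdot|(U\cap yUy^{-1})(k)|,
\]
which is universal. The uniform projection of $\mathcal I$ has squared norm
\[
|W_H|^{-1}\sum_w|T_w(k)|\,b_w^2,
\]
which is universal as well. The character $\mathcal I$ is uniform exactly when these two numbers are equal. So it suffices to prove uniformity for $k=\FF_{p'}$ with $p'$ large.

Precup and Sommers \cite{PS22} proved over $\C$ that every simple summand of the direct image of the constant sheaf under $H\times^B\mathrm{Lie}(U)\to\mathrm{Lie}(H)$ is a shift of a summand of the Springer sheaf. By spreading out, the same holds in large characteristic. Under the exponential map, the trace function of this direct image is a multiple of $\mathcal I$. The trace functions of the summands of the Springer sheaf are combinations of Green functions. Each Green function, extended by zero, equals $|T_w(k)|^{-1}\sum_\vartheta R_{w,\vartheta}$ and is therefore uniform. This completes the proof of the lemma.\qed

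\end{document}
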